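\documentclass[10pt,a4paper]{amsart}
\usepackage{amssymb,esint}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\newcommand\R{\mathbb R}
\newcommand\C{\mathbb C}
\newcommand\Z{\mathbb Z}
\newcommand\T{\mathbb T}
\newcommand\E{\mathbb E}
\newcommand\cC{\mathcal C}
\newcommand\cG{\mathcal G}
\newcommand\cN{\mathcal N}
\newcommand\cT{\mathcal T}
\newcommand\cU{\mathcal U}
\newcommand\gh{\mathfrak h}
\newcommand\gk{\mathfrak k}
\renewcommand\phi{\varphi}
\newcommand\eM{\varepsilon_{\rm M}}
\newcommand\pscal[1]{\langle #1\rangle}

\title[Dielectric permittivity in many-body Schr\"odinger theory]{The Dielectric Permittivity of Crystals in many-body Schr\"odinger theory}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Canc\`es and Lewin derived the macroscopic Poisson equation of a dielectric crystal from the reduced Hartree-Fock model. We derive it from the many-body Schr\"odinger equation. The crystal is made of closed-shell atoms or molecules, for instance helium, on a cubic lattice of large but fixed spacing $a$. The nuclei are point-like, the electrons are fermions, and the interaction is the unscreened Coulomb potential. First, we prove that the exact ground state energy in the presence of an external charge obeys Coulomb's law in a medium with a constant permittivity tensor $\eM$, up to an error which is uniform in the size of the supercell. Second, we show that the rescaled total potential converges to the solution of $-{\rm div}(\eM\nabla W)=4\pi\nu$, and we find the far field of a localized defect. For non-polar molecules of polarizability $\alpha$ one has $\eM=1+4\pi\alpha a^{-3}+o(a^{-3})$. Nothing is assumed about the spectrum of the crystal. The proof combines a polymer expansion for continuum fermions with a renormalization group analysis of the electrostatic field.
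\end{abstract}

\maketitle

\section{Introduction}

At the macroscopic scale, the response of an insulator to a static charge is described by a single matrix, its dielectric permittivity. The quantum origin of this matrix is a classical subject in solid state physics. Adler \cite{Adler} and Wiser \cite{Wiser} computed it in the mean-field approximation, and Kohn \cite{Kohn} argued from the formal perturbation series that Coulomb's law with a constant permittivity remains exact for interacting electrons. To our knowledge, the rigorous derivations for quantum crystals have all been carried out in mean-field models.

In \cite{CL}, Canc\`es and Lewin studied the reduced Hartree-Fock model of \cite{CDL}, assuming that the mean-field operator has a band gap. They inserted a charge $\nu_\eta(x)=\eta^3\nu(\eta x)$ in the crystal and proved that the rescaled total potential converges, as $\eta\to0$, to the solution of
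\begin{equation}\label{eq:Poisson}
\boxed{-{\rm div}(\eM\nabla W_\nu)=4\pi\nu}
\end{equation}
with $\eM$ given by the Adler-Wiser formula. This analysis has been extended to time-dependent fields \cite{CS}, polarons \cite{LR}, finite supercells \cite{GL} and positive temperature \cite{ChS}.

Much less is known for the Schr\"odinger equation itself. The energy per unit volume of a crystal has a thermodynamic limit \cite{Fef,HLS}. This determines the energy of a sample of side $L$ up to $o(L^3)$, whereas the dielectric energy of $\nu_\eta$ is of order $\eta$. The van der Waals expansion of \cite{AS} deals with a fixed number of atoms whose distances tend to infinity. Ballenegger and Martin \cite{BM} identified the atomic polarizability in the response of the hydrogen plasma, graph by graph, in a limit of vanishing temperature and density. The existence of a dielectric constant at fixed parameters is known for the classical dipole gas at small activity \cite{GK,BY,Dim}. Two questions thus remain:
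\begin{enumerate}
\item does the exact ground state of a crystal obey \eqref{eq:Poisson}, with a finite constant matrix $\eM$?
\item if so, how is $\eM$ related to the atoms of which the crystal is made?
\end{enumerate}

We answer both questions for crystals of closed-shell molecules whose lattice constant $a$ exceeds a threshold depending only on the molecule. The number $a$ stays fixed while the size of the crystal and the length $\eta^{-1}$ tend to infinity. Our only spectral assumption concerns one isolated molecule, and we verify it for helium. The threshold is not explicit, and we make no claim at the equilibrium density of real solids. The bulk limit is taken along periodic supercells whose sides are powers of two.

The main difficulty is that the interaction between two fluctuating dipoles decays like $|x|^{-3}$. It is not summable, however large $a$ is, so the usual perturbation theory of gapped phases does not apply uniformly in the volume. This same tail produces the screening. Moreover the electrons move from one molecule to another, so that the molecules are not exactly neutral.

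We represent the long-range part of the Coulomb interaction by a Gaussian field which is a white noise in imaginary time. For each realization of the field, we expand the electronic propagator in polymers, using Yarotsky's idea \cite{Yar} of estimating inclusion-exclusion terms by the Schwarz lemma. We then integrate the field scale by scale. This renormalization group goes back to Brydges and Yau \cite{BY}. We use finite range covariances as in \cite{Bry,Dim}, the reblocking of \cite{ABKM}, and covariances with matching upper and lower bounds as in \cite{Buc}. The theorems of these works do not cover our situation, in which the marginal coupling is an operator in the time variable and large fields must be controlled at no cost per unit time. We therefore prove all the estimates that we need.

Section~\ref{sec:model} describes the model. Section~\ref{sec:response} contains our estimate on the ground state energy. In Section~\ref{sec:macro} we deduce \eqref{eq:Poisson} and compute $\eM$ to leading order in $a^{-1}$. The proofs are given in Section~\ref{sec:proofs}.

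\section{The Schr\"odinger model for molecules and crystals}\label{sec:model}

\subsection{The isolated molecule}
Consider finitely many nuclei with charges $z_l>0$ and positions $R_l\in\R^3$, the total charge $Z=\sum_lz_l$ being an integer. In atomic units, the Hamiltonian of $n$ electrons is
$$H_n^{\rm mol}=\sum_{i=1}^n\Big(-\frac{\Delta_i}2-\sum_l\frac{z_l}{|x_i-R_l|}\Big)+\sum_{i<j}\frac1{|x_i-x_j|}\qquad\text{on }\bigwedge^nL^2(\R^3,\C^2).$$
Let $E_n$ be the bottom of its spectrum, with $E_0=0$. We assume throughout that
\begin{equation}\tag{A}
\begin{gathered}
E_Z\text{ is a simple eigenvalue, and there is }\mu<0\text{ such that}\\
E_n-\mu n>E_Z-\mu Z\quad\text{for all }n\ne Z.
\end{gathered}
\end{equation}
The second condition says that it costs energy to transfer electrons between distant copies of the molecule. Conditions of this kind are also used in \cite{AS}.

\begin{proposition}[Helium]\label{prop:He}
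The helium atom satisfies {\rm(A)}.
\end{proposition}

By the HVZ theorem $E_Z$ is isolated, and the normalized ground state $\Phi$ decays exponentially \cite{RS}. Since $E_Z$ is simple, $\Phi$ can be chosen real and is a spin singlet; in particular $Z$ is even. Let $d=\sum_lz_lR_l-\sum_ix_i$ be the dipole operator. The molecule is \emph{non-polar} if $\pscal{\Phi,d\,\Phi}=0$, which is the case for an atom. Its polarizability is then the positive definite matrix $\alpha$ given by
$$k^T\alpha k=2\big\langle (k\cdot d)\Phi,(H_Z^{\rm mol}-E_Z)^{-1}(k\cdot d)\Phi\big\rangle .$$

\subsection{The perfect crystal}
We put one molecule at each point of $a\Z^3$ and take $a$ as the unit of length. The supercell is the torus $\T_L=\R^3/L\Z^3$, where $L\ge4$ is always a power of two. With $\Lambda=\Z^3/L\Z^3$, the nuclear charge is
$$\rho^{\rm nuc}=\sum_{c\in\Lambda}\rho_c^{\rm nuc},\qquad\rho_c^{\rm nuc}=\sum_lz_l\,\delta_{c+R_l/a}.$$
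The periodic Coulomb kernel is $G_L(x)=4\pi L^{-3}\sum_{k\ne0}|k|^{-2}e^{ik\cdot x}$, where $k$ runs over $(2\pi/L)\Z^3$. Up to the constant nuclear repulsion, the Hamiltonian of the $N=ZL^3$ electrons is
\begin{equation}\label{eq:HL}
\boxed{H_L=\sum_{i=1}^N\Big(-\frac{\Delta_i}{2a^2}-\frac1a\,G_L\star\rho^{\rm nuc}(x_i)\Big)+\frac1a\sum_{i<j}G_L(x_i-x_j)}
\end{equation}
on $\bigwedge^NL^2(\T_L,\C^2)$. It has a compact resolvent.

\subsection{The perturbed crystal}
We write $\widehat\nu(k)=\int_{\R^3}\nu(x)e^{-ik\cdot x}dx$. An \emph{external charge of radius} $R\ge1$ is a real function $\nu$ supported in $\{|x|\le R\}$ such that
$$[\nu]_R:=\sup_{k\in\R^3}(1+R|k|)^{20}|\widehat\nu(k)|<\infty .$$
This quantity is scale invariant: $[\nu_\eta]_{R/\eta}=[\nu]_R$. The Coulomb energy in a medium of permittivity $\varepsilon$ is
$$D_L^\varepsilon(\nu,\nu')=\frac{4\pi}{L^3}\sum_{k\neq0}\frac{\overline{\widehat\nu(k)}\,\widehat{\nu'}(k)}{k^T\varepsilon k},$$
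and we write $D_L$ when $\varepsilon=1$. Let $\rho=\rho^{\rm nuc}-\sum_i\delta_{x_i}$ be the charge of the crystal, and $\rho(V)=\int V\,d\rho$. In the presence of $\nu$ the Hamiltonian is
$$H_L(\nu)=H_L+\frac1a\rho(G_L\star\nu)+\frac1{2a}D_L(\nu,\nu).$$
We denote its lowest eigenvalue by $E_L(\nu)$.

\section{Response to an external charge}\label{sec:response}

Set $\delta_a=a^{-2}$ if the molecule is non-polar, and $\delta_a=1$ otherwise. Our main result is the following.

\begin{theorem}[Screened Coulomb law]\label{thm:energy}
There are positive constants $a_0,c_*,C$, depending only on the molecule, and for every $a\ge a_0$ a symmetric $3\times3$ matrix $\eM\ge1$, with the following property. Let $\nu,\nu'$ be external charges of radii $R\le R'\le L$ such that
$$q:=[\nu]_R\le c_*aR^{3/4},\qquad q':=[\nu']_{R'}\le c_*aR'^{3/4}.$$
Then
\begin{multline}\label{eq:main}
\Big|a\big(E_L(\nu+\nu')-E_L(\nu)\big)-D_L^{\eM}(\nu,\nu')-\frac12D_L^{\eM}(\nu',\nu')\Big|\\
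\le C\delta_a\,q'\Big(\frac1{R'^{9/8}}+\frac{q+q'}{aR'^{3/2}}\Big).
\end{multline}
\end{theorem}

For charges of order one, the Coulomb terms are of order $1/R'$, and the error is smaller by a factor $R'^{-1/8}$. The two energies on the left are each of order $L^3$, while the error does not depend on $L$. The estimate concerns the full nonlinear response. It determines $\eM$ uniquely, so $\eM$ is a scalar when the molecule has the symmetry of the cube.

\section{Macroscopic dielectric permittivity}\label{sec:macro}

Let $\Psi$ be any ground state of $H_L(\nu)$, with electronic density $\rho_\Psi$. The total electrostatic potential, in units of $1/a$, is the periodic function
$$V_{\nu,L}=G_L\star(\nu+\rho^{\rm nuc}-\rho_\Psi).$$

\begin{theorem}[Macroscopic Poisson equation]\label{thm:macro}
Let $a\ge a_0$ and $\nu\in C_c^\infty(\R^3,\R)$. The following limits hold in $\mathcal D'(\R^3)$ when $\eta\to0$ and $\eta L\to\infty$, for any choice of the ground states.
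\begin{enumerate}
\item The rescaled potential $\eta^{-1}V_{\nu_\eta,L}(\eta^{-1}x)$ converges to the solution $W_\nu$ of \eqref{eq:Poisson} which vanishes at infinity.
\item If $\nu$ has radius $R$ and $[\nu]_R\le c_*aR^{3/4}$, then
$$\eta^{-1}V_{\nu,L}(\eta^{-1}x)\longrightarrow\frac{\int_{\R^3}\nu}{\sqrt{\det(\eM)\;x^T\eM^{-1}x}}.$$
\end{enumerate}
\end{theorem}

One may in particular let $L\to\infty$ first. Part (1) is the many-body counterpart of \cite[Theorem 3]{CL}. In part (2) the defect stays at the scale of the lattice, and any given $\nu$ is allowed if $a$ is large enough. Although the number of electrons is unchanged, the charge seen from far away in an isotropic crystal is $\eM^{-1}\int\nu$. In the mean-field model this phenomenon is the source of \cite[Theorem 2]{CL}.

The next result shows that the screening is not trivial.

\begin{theorem}[Permittivity and polarizability]\label{thm:dilute}
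If the molecule is non-polar, then
$$\boxed{\eM=1+\frac{4\pi\alpha}{a^3}+o(a^{-3})}\qquad\text{as }a\to\infty .$$
\end{theorem}

This is the first term of the Clausius-Mossotti formula. In particular, a helium crystal of sufficiently large lattice constant is a dielectric with a scalar permittivity $1<\eM<\infty$.

\section{Proofs}\label{sec:proofs}

Sections~\ref{sec:prelim}--\ref{sec:iterate} treat a general gas of polymers coupled to a Gaussian field. There, $C$ denotes a numerical constant. Four parameters $b,A,\delta_*,g_*$ will be fixed in this order, the first two large and the last two small. Until $b$ is fixed, constants depending on it are written $C_b$. The crystal enters in Section~\ref{sec:crystal}.

\subsection{Preliminaries}\label{sec:prelim}

Let $M=2^{10}$ and let $b$ be a power of two with $b^{3/8}\ge M$. We put
$$\ell_j=b^j,\quad T_j=M^j,\quad\sigma_j(k)=\frac{\ell_j^2}{(1+\ell_j|k|)^{20}},\quad\omega_j(k)=\min(1,\ell_j^2|k|^2).$$
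Summing geometric series gives
\begin{equation}\label{eq:sigma}
|k|^2\sum_{m\ge j}\sigma_m\le C(1+\ell_j|k|)^{-18},\qquad|k|^2\sum_{m\le j}\sigma_m\le C\omega_j.
\end{equation}

\subsubsection*{The Coulomb kernel}
We use a decomposition of the type introduced in \cite{FdL}. Let $u_0$ be the convolution square of a nonzero, nonnegative, smooth radial function supported in $\{|x|\le1/200\}$. Let $u$ be the multiple of $\int_0^1s^{16}u_0(\cdot/s)\,ds$ for which $\int_0^\infty u(re_1)\,dr=1$. Then $\widehat u$ is a multiple of $\int_0^1s^{19}\widehat{u_0}(sk)\,ds$, hence is comparable to $(1+|k|)^{-20}$. We have
$$\frac1{|x|}=w+v,\quad w=\int_0^1u\Big(\frac xr\Big)\frac{dr}{r^2},\quad v=\sum_{m\ge0}v_m,\quad v_m=\int_{\ell_m}^{\ell_{m+1}}u\Big(\frac xr\Big)\frac{dr}{r^2}.$$
The function $w\ge0$ vanishes for $|x|>1/100$, the function $v\geq0$ is bounded, and $v_m$ vanishes for $|x|>\ell_{m+1}/100$. Moreover
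$$C_b^{-1}\sigma_m\le\widehat{v_m}\le C_b\sigma_m,\qquad0\le|k|^2\widehat w\le C\omega_0.$$

\subsubsection*{Polymers}
Space-time is $\T_L\times\{1,\dots,T\}$, where $T=T_{j_*}$ and $\ell_{j_*}>L$. The \emph{axis} is the set $\{x=0\}$. For $j\le j_*$ we use nested partitions into $j$-\emph{blocks}. A $j$-block is the product of a cube of side $\min(\ell_j,L)$ and of $T_j$ consecutive times. The cubes of the $0$-blocks are centred on $\Lambda$. Two blocks \emph{touch} if their positions differ by at most one block in each of the four directions. A \emph{polymer} is a nonempty union of blocks which is connected for this relation.

If $X$ is a union of $j$-blocks, $|X|$ is their number and $\overline X$ is the union of the $(j+1)$-blocks meeting $X$. We denote by $X^r$ the set $X$ enlarged by $r\ell_j$ in each space direction and by $rT_j$ in time.

\subsubsection*{Fields}
Let $\gk,\gh$ be real separable Hilbert spaces and $\iota:\gk\to\gh$ a map of Hilbert-Schmidt norm one. A \emph{field} is a function $\phi_n(x)$ on space-time with values in the complexification of $\gh$. Derivatives are always taken in $x$. For a $j$-block $B$ we set
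$$\|\phi\|_j=\max_{0\le m\le4}\ell_j^{m+1/4}\sup|\nabla^m\phi|,\qquad|\phi|_{j,B}=\max_{1\le m\le4}\ell_j^{m+1/4}\sup_{B^{1/10}}|\nabla^m\phi|.$$

Choose functions $0\le\vartheta_B\le1$, equal to $1$ on $B^{1/10}$ and to $0$ outside $B^{1/5}$, with $|\nabla^m\vartheta_B|\le C\ell_j^{-m}$ for $m\le2$. They are independent of $x$ if $\ell_j\ge L$. Let $\vartheta_X=1-\prod_{B\subset X}(1-\vartheta_B)$. As $1-\vartheta_X$ is nonnegative with Hessian $O(\ell_j^{-2})$,
\begin{equation}\label{eq:Glaeser}
|\nabla\vartheta_X|^2\le C\ell_j^{-2}(1-\vartheta_X).
\end{equation}
For real $\phi\in H^6$, define $y_{j,m}(\phi)=(\ell_j^{m-1}|\nabla^m\phi|-\ell_j^{-5/4})_+^2$ and
$$\Gamma_j^{\kappa,\kappa'}(X,\phi)=\kappa\int\vartheta_X\,y_{j,1}(\phi)+\kappa'\sum_{m=2}^6\int_{X^{1/5}}y_{j,m}(\phi).$$
Here and in Lemma~\ref{lem:reg}, integrals include the sum over times and use the measure $\max(1,\ell_j/L)^3dx$. The cube of a $j$-block thus always has measure $\ell_j^3$. The Sobolev inequality, applied in each block at the time where the supremum is reached, gives
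\begin{equation}\label{eq:Sob}
\sum_{B\subset X}|\phi|_{j,B}^2\le C_1|X|+C_1\ell_j^{-1/2}\,\Gamma_j^{1,1}(X,\phi).
\end{equation}
Let $\kappa_0=1$ and $\kappa_j=\kappa_{j-1}+C_1\ell_j^{-1/2}$, so that $\kappa_j\le3/2$ for large $b$. The \emph{regulators}
$$\cG_j=\exp\Gamma_j^{\kappa_j,1},\qquad\cG'_j=\exp\Gamma_j^{\kappa_{j-1},1/2}\quad(j\geq1)$$
measure the growth allowed at large fields. They factorize over the components of $X$, equal $1$ at $\phi=0$, and are nondecreasing along rays. By \eqref{eq:Sob},
\begin{equation}\label{eq:room}
\cG_j'(X,\phi)\exp\sum_{B\subset X}|\phi|_{j,B}^2\le e^{C_1|X|}\cG_j(X,\phi).
\end{equation}

\subsubsection*{Activities}
An \emph{activity} at scale $j$ assigns to each polymer $X$ a holomorphic function $K(X,\cdot)$ on the set of fields $\phi+\xi$, with $\phi\in H^6$ real and $\|\xi\|_j<1$. We require that it take the same value on two fields whose difference on $X^{1/10}$ depends only on time. We put
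$$\|K\|_j=\sup_{X,\phi,\xi}\frac{A^{|X|}|K(X,\phi+\xi)|}{\cG_j(X,\phi)},\qquad\Xi(K,\phi)=\sum_XK(X,\phi).$$
The last sum is over all unions of blocks, $K$ being extended multiplicatively over components, with $K(\emptyset)=1$.

\subsubsection*{Covariances and sources}
For a vector of $\gk^T$, $|\cdot|$ is the largest norm of its components. For a $T\times T$ matrix of operators, $|\cdot|$ is the largest sum of the norms of the entries in a row or a column; it dominates the operator norm. A \emph{covariance} $\cC$ is a convolution kernel on $\R^3$ with values in the operators on $\gk^T$, whose Fourier transform is even, real, symmetric and nonnegative. It has \emph{range} $(\ell,T')$ if $\cC_{nn'}(x)=0$ whenever $|x|>\ell$ or $|n-n'|>T'$. We write $\E_\cC$ for the expectation over the real centred Gaussian field whose covariance is the periodization of $\iota\cC\iota^*$.

A \emph{source of type} $(J,q)$ is a sum $\psi=\sum_{m\ge J}\psi_m$ of functions from $\R^3$ to the complexification of $\gk^T$, with $\psi_m$ supported in $\{|x|\le\ell_m\}$ and $|\widehat{\psi_m}|\le q\sigma_m$. We identify it with the field obtained by periodizing it and applying $\iota$.

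No activity depends on the mode $k=0$. We omit this mode from the terms of index $m$ when $\ell_m>L$, and from all infinite sums over $m$. With this convention,
\begin{equation}\label{eq:psinorm}
\|\psi_m\|_j\le Cq\,\ell_j^{1/4}\ell_m^{-1}\qquad(m\ge j).
\end{equation}

\subsection{Integrating the regulator}

The point of the next lemma is that the cost per block is bounded, although a block contains $T_j$ times. This is the purpose of the threshold in $y_{j,m}$.

\begin{lemma}[Large fields]\label{lem:reg}
Let $|\widehat\cC|\le g'\sigma_j$, with $g'$ below a numerical constant. Let $X$ and $U$ be unions of $j$-blocks and of $(j+1)$-blocks with $X^{1/5}\subset U^{1/10}$. Then, the expectation being over $\zeta$,
$$\E_\cC\,\cG_j(X,\phi+\zeta)\le2^{|X|}\,\cG'_{j+1}(U,\phi).$$
For $\phi=0$ the bound $2^{|X|}$ also holds when $j=j_*$.
\end{lemma}

\begin{proof}
Write $\ell=\ell_j$ and $s=\ell^{-5/4}$. Consider the sections $\Delta$, at a single time, of the blocks touching $X$. There are at most $81T_j|X|$ of them. Let $\Delta'$ be $\Delta$ enlarged by $\ell/5$ in space. Choose functions $\theta_\Delta$, smooth at scale $\ell$ and supported in $\Delta'$, whose sum is $1$ on $X^{1/5}$. Put
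$$N_\Delta=\sum_{m=0}^8\int_{\Delta'}\ell^{2m-2}|\nabla^m\zeta|^2.$$
Call $\Delta$ \emph{bad} if $N_\Delta>c_1\ell^{1/2}=c_1s^2\ell^3$, and set $\zeta'=\sum_{\rm bad}\theta_\Delta\zeta$ and $N_{\rm bad}=\sum_{\rm bad}N_\Delta$. For $c_1$ small, the Sobolev inequality gives $\ell^{m-1}|\nabla^m(\zeta-\zeta')|\le s/2$ on $X^{1/5}$ for $m\le6$.

The function $F(p)=(|p|-s/2)_+^2$ is the squared distance to a ball. Its gradient is $2$-Lipschitz and $|F'|=2\sqrt F$. Hence, on $X^{1/5}$,
$$y_{j,1}(\phi+\zeta)\le F(\nabla\phi+\nabla\zeta')\le F(\nabla\phi)+F'(\nabla\phi)\cdot\nabla\zeta'+|\nabla\zeta'|^2.$$
We integrate the middle term by parts, and use \eqref{eq:Glaeser} and $\ell|\nabla^2\phi|\le s+y_{j,2}(\phi)^{1/2}$:
\begin{align*}
\int\vartheta_XF'(\nabla\phi)\cdot\nabla\zeta'&\le C\int|\zeta'|\Big(|\nabla\vartheta_X|\sqrt{F(\nabla\phi)}+\vartheta_X|\nabla^2\phi|\Big)\\
&\le\int_{X^{1/5}}\big((1-\vartheta_X)F(\nabla\phi)+y_{j,2}(\phi)\big)+CN_{\rm bad}.
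\end{align*}
Next, $F(\nabla\phi)\le y_{j+1,1}(\phi)$ and $y_{j,2}(\phi)\le b^{-2}y_{j+1,2}(\phi)$, while for $m\ge2$
$$y_{j,m}(\phi+\zeta)\le2b^{-2}y_{j+1,m}(\phi)+2\ell^{2m-2}|\nabla^m\zeta'|^2.$$
Since $\vartheta_U=1$ on $X^{1/5}$, we obtain $\cG_j(X,\phi+\zeta)\le\cG'_{j+1}(U,\phi)\,e^{CN_{\rm bad}}$.

For a set $\mathcal Y$ of sections, $\sum_{\Delta\in\mathcal Y}N_\Delta$ is a nonnegative quadratic form in a standard Gaussian vector. As $\ell^{-2}(1+\ell|k|)^{16}\sigma_j=(1+\ell|k|)^{-4}$, its norm is at most $Cg'$ and its trace at most $Cg'|\mathcal Y|$. Thus $\E\exp(\lambda\sum_{\mathcal Y}N_\Delta)\le e^{|\mathcal Y|}$ for $\lambda=1/(Cg')$. Summing over the possible sets of bad sections,
$$\E\,e^{CN_{\rm bad}}\le\Big(1+e^{1-(\lambda-C)c_1\ell^{1/2}}\Big)^{81T_j|X|}.$$
This is at most $2^{|X|}$ for small $g'$, because $\ell^{1/2}\ge T_j$.
\end{proof}

\subsection{One renormalization step}

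We follow two activities at once: $K^\circ$ describes the unperturbed bulk, and $K$ includes the sources. A pair $(K,K^\circ)$ at scale $j$ is \emph{admissible} if
\begin{itemize}
\item $K(X)=K^\circ(X)$ unless $X^1$ meets the axis;
\item $\overline{K^\circ(X,\phi)}=K^\circ(X,-\overline\phi)$;
\item when $L\ge10^3\ell_j$, $K^\circ$ is invariant under the translations of $\ell_j\Z^3$.
\end{itemize}

\begin{lemma}[Contraction]\label{lem:step}
One can choose $b,A,\delta_*,g_*$ so that the following holds for $j<j_*$, $\delta\le\delta_*$ and $g\le g_*$. Let $(K,K^\circ)$ be admissible at scale $j$, with norms at most $\delta$. Let $\cC$ have range $(\ell_{j+1}/10,T_{j+1}/10)$ and satisfy $|\widehat\cC|\le2g\widehat{v_j}$. Let $\psi_j$ be a field supported in $\{|x|\le\ell_j\}$ with $\|\psi_j\|_j\le1/2$. Then
\begin{equation}\label{eq:step}
\E_\cC\,\Xi(K,\phi+\psi_j+\zeta)=e^{e^\circ+r-\frac12\pscal{\phi,\chi\phi}}\;\Xi(K_+,\phi),
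\end{equation}
where $(K_+,K_+^\circ)$ is admissible at scale $j+1$ with norms at most $b^{-3/8}\delta$, and $|r|\le C\delta T$. The bilinear form
$$\pscal{\phi,\chi\phi}=\sum_{i,i'=1}^3\int_{\T_L}\pscal{\partial_i\phi,\chi^{ii'}\partial_{i'}\phi}_{\gh^T}\,dx$$
is real and symmetric. The matrices $\chi^{ii'}$ do not depend on $x$, have range $130T_j$ in time, and satisfy $|\chi^{ii'}|\le C\delta T_j\ell_j^{-1/2}$. The objects $e^\circ,\chi,K_+^\circ$ depend only on $K^\circ$ and $\cC$, while $r$ and $K_+$ are holomorphic in $(K,\psi_j)$.
\end{lemma}

\begin{proof}
\emph{Step 1: geometry.} A polymer is \emph{small} if $|X|<64$ and \emph{large} otherwise. A walk of at most $2|X|$ steps visits all its blocks, and $M$ consecutive blocks of the walk meet at most $16$ blocks of scale $j+1$. Hence $|\overline X|\le16(1+2|X|/M)$, which gives $|X|\ge2|\overline X|$ for large polymers.

In each small polymer we select a block $B(X)$. It is the first one in lexicographic order if $L\ge10^3\ell_j$, a rule which commutes with translations, and is arbitrary otherwise. Set $\pi(X)=\overline{B(X)}$ if $X$ is small, and $\pi(X)=\overline X$ if it is large. In both cases $X^{1/5}\subset\pi(X)^{1/10}$.

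\emph{Step 2: extraction.} Define
$$F_B(\phi)=\sum_{X\text{ small},\ B(X)=B}\E_\cC\,K(X,\phi+\psi_j+\zeta),$$
and define $F_B^\circ$ in the same way from $K^\circ$ and $\psi_j=0$. By Lemma~\ref{lem:reg},
\begin{equation}\label{eq:FB}
|F_B(s\phi+\xi)|\le C\delta A^{-1}\cG'_{j+1}(\overline B,\phi)\qquad(0\le s\le1,\ \|\xi\|_j<1/2),
\end{equation}
and likewise for $F_B^\circ$. These functions only see the field on $B^{64}$. After multiplication by a cut-off, they can be differentiated in the direction of any field defined on $B^{65}$, such as a polynomial in $x$.

Let $\Pi_B\phi$ be, at each time, the polynomial of degree at most $3$ whose derivatives of order at most $3$ have the same averages as those of $\phi$ on the cube of $B$. Let $\phi^x(x')=\nabla\phi(x)\cdot(x'-x)$. If $L\ge10^3\ell_j$, we put
$$P_B(\phi)=F_B(0)+DF_B^\circ(0)[\Pi_B\phi]+\frac12\fint D^2F_B^\circ(0)[\phi^x,\phi^x]\,dx,$$
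the average being over the cube of $B$. Otherwise we put $P_B=F_B(0)$.

Constants do not contribute to the linear term. That term is therefore a linear function of the averages of the derivatives of $\phi$ of orders $1$ to $3$, with the same coefficients for all spatial translates of $B$. Its sum over the torus vanishes. Thus
$$\sum_BP_B(\phi)=e^\circ+r-\tfrac12\pscal{\phi,\chi\phi},\qquad e^\circ=\sum_BF_B^\circ(0),\qquad r=\sum_B(F_B-F_B^\circ)(0).$$
Only blocks near the axis contribute to $r$, so $|r|\le C\delta T$. The symmetry of $K^\circ$ makes $\chi$ real. A linear field of slope one has norm $O(\ell_j^{5/4})$ on $B^{65}$. By Cauchy's inequality the entries of $\chi^{ii'}$ are $O(\delta\ell_j^{5/2}\ell_j^{-3})$, which proves the stated bound.

\emph{Step 3: the new activity.} For a union $U$ of $(j+1)$-blocks, let
\begin{equation}\label{eq:Kplus}
K_+(U,\phi)=\sum_{X,Y}\E_\cC\,K(X,\phi+\psi_j+\zeta)\prod_{B\subset Y}\big(e^{-P_B(\phi)}-1\big).
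\end{equation}
The sum is over the unions $X,Y$ of $j$-blocks for which $\overline Y\cup\bigcup_i\pi(X_i)=U$, the $X_i$ being the components of $X$. All the factors only see $U^{1/10}$. These neighbourhoods are separated, for distinct components of $U$, by more than the range of $\cC$. Hence $K_+$ factorizes over components, and summing over $U$ gives \eqref{eq:step}. We define $K_+^\circ$ in the same way from $K^\circ$ and $\psi_j=0$. The new pair is admissible by construction.

To bound \eqref{eq:Kplus}, let $U$ be a polymer and $\phi'=\phi+\xi$, with $\phi$ real and $\|\xi\|_{j+1}<1$. Note that $\|\xi\|_j<1/4$.

\emph{Step 4: small polymers at first order.} If $U$ is a single block, \eqref{eq:Kplus} contains $\sum_{B\subset U}(F_B-P_B)(\phi')$. With $\varrho=1+|\phi|_{j+1,U}$, we have on $B^{65}$
$$\ell_j^{m+1/4}|\nabla^m\phi'|\le b^{-m-1/4}\varrho\qquad(1\le m\le4).$$
Let $x$ be in the cube of $B$. The scale-$j$ norms on $B^{65}$ of $\phi'-\phi'(x)$, of $\phi'-\phi'(x)-\phi'^x$ and of $\phi'-\Pi_B\phi'$ are then at most $Cb^{-5/4}\varrho$, $Cb^{-9/4}\varrho$ and $Cb^{-17/4}\varrho$ respectively.

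Suppose that $F_B=F_B^\circ$ and $L\ge10^3\ell_j$. We expand $s\mapsto F_B(s\phi')$ to second order, and estimate the derivatives by \eqref{eq:FB} and Cauchy's inequality. The errors in the linear and quadratic terms and the remainder give
$$|F_B-P_B|(\phi')\le C\delta A^{-1}\big(b^{-17/4}+b^{-7/2}+b^{-15/4}\big)\varrho^3\,\cG'_{j+1}(U,\phi).$$
There are at most $Mb^3$ such blocks in $U$. The number of the other blocks is at most $C$. For them we use that $F_B(\phi')-F_B(0)$ and $P_B(\phi')-F_B(0)$ are both bounded by $C\delta A^{-1}b^{-5/4}\varrho^2\cG'_{j+1}(U,\phi)$. By \eqref{eq:room}, the total contribution to $\|K_+\|_{j+1}$ is at most $Cb^{-1/2}\delta$.

\emph{Step 5: the other terms.} We have $|P_B(\phi')|\le C\delta(1+|\phi|^2_{j+1,\overline B})$. For small $\delta$, it follows that
$$\delta^{-1}|e^{-P_B}-1|+\delta^{-2}|e^{-P_B}-1+P_B|\le C_b\exp\big(|\phi|_{j+1,\overline B}^2/(Mb^3)\big).$$
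The remainders $e^{-P_B}-1+P_B$ left over from Step 4 thus contribute at most $C_bA\delta^2$. By Lemma~\ref{lem:reg} and \eqref{eq:room}, the term $(X,Y)$ of \eqref{eq:Kplus} is at most
$$(C_b\delta)^{|Y|}\prod_i\Big(\delta(2/A)^{|X_i|}\Big)\,e^{C_1|U|}\,\cG_{j+1}(U,\phi),$$
and there are at most $C_b^{|U|}$ terms. If $Y=\emptyset$ and $X$ is one large polymer, then $|X|\ge2|U|$. For large $A$ these terms contribute at most $C_b\delta/A$. Each remaining term has at least two factors. Each factor is at most $C_bA^2\delta(2/A)^{2n}$, where $n$ is the number of blocks of its image $\pi(X_i)$ or $\overline B$, and these images cover $U$. These terms contribute at most $C_bA^4\delta^2$.

Altogether $\|K_+\|_{j+1}\le(Cb^{-1/2}+C_bA^{-1}+C_bA^4\delta)\delta$, and the same holds for $K_+^\circ$. We choose $b$, then $A$, then $\delta_*$.
\end{proof}

\subsection{Integrating all the scales}\label{sec:iterate}

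From now on $b$ and $A$ are fixed. For an admissible pair at scale $0$, set
$$\mathcal Z(\psi)=\E_{gv}\,\Xi(K,\phi+\psi),$$
where the covariance $gv$ acts as a scalar on $\gk^T$. For a form as in Lemma~\ref{lem:step}, we write $\widehat\chi(k)=\sum k_ik_{i'}\,\iota^*\chi^{ii'}\iota$.

\begin{proposition}[Effective Gaussian theory]\label{prop:RG}
After decreasing $g_*$, let $g\le g_*$ and let $(K,K^\circ)$ be admissible at scale $0$ with norms at most $\delta\le\delta_*$. There is a form $\chi=\sum_j\chi_j$, depending only on $K^\circ$ and $g$, with
\begin{equation}\label{eq:chij}
|\widehat{\chi_j}(k)|\le C\delta\ell_j^{-1/2}|k|^2,
\end{equation}
for which the following holds. Let $\psi,\psi'$ be sources of types $(J,q)$ and $(J',q')$, where $J\le J'\le j_*$, $q\le c_2\ell_J^{3/4}$ and $q'\le c_2\ell_{J'}^{3/4}$, with a numerical constant $c_2>0$. Then $\mathcal Z(\psi)\ne0$ and
\begin{multline*}
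\bigg|\log\Big|\frac{\mathcal Z(\psi+\psi')}{\mathcal Z(\psi)}\Big|+{\rm Re}\Big(\mathcal B(\psi,\psi')+\frac12\mathcal B(\psi',\psi')\Big)\bigg|\\
\le C\delta Tq'\Big(\ell_{J'}^{-9/8}+(q+q')\ell_{J'}^{-3/2}\Big),
\end{multline*}
where $\mathcal B$ is the bilinear form
$$\mathcal B(\psi,\psi')=\frac1{L^3}\sum_{k\ne0}\Big\langle\widehat\psi(-k),\,\widehat\chi(k)\Big(1+\frac{4\pi g}{|k|^2}\widehat\chi(k)\Big)^{-1}\widehat{\psi'}(k)\Big\rangle.$$
\end{proposition}

\begin{proof}
\emph{Step 1: the iteration.} At stage $j$ we have a pair $(K_j,K_j^\circ)$ with norms at most $\delta\ell_j^{-3/8}$, a covariance $\cC^{(j)}=\sum_{m\ge j}\cC_m^{(j)}$ and a source $\psi^{(j)}=\sum_{m\ge j}\psi_m^{(j)}$. Initially $\cC_m^{(0)}=gv_m$ and $\psi^{(0)}=\psi$. We maintain the following properties: $\cC_m^{(j)}$ is a covariance of range $(\ell_{m+1}/10,T_{m+1}/10)$,
\begin{equation}\label{eq:ind}
|\widehat\cC_m^{(j)}-g\widehat{v_m}|\le\tfrac12g\widehat{v_m},\qquad\text{and }\psi^{(j)}\text{ is of type }(\max(j,J),2q).
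\end{equation}
By \eqref{eq:psinorm}, $\sum_m\|\psi_m^{(j)}\|_j\le1/8$ if $c_2$ is small.

We apply Lemma~\ref{lem:step} with $\cC_j^{(j)}$ and $\psi_j^{(j)}$. It produces $r_j$ and $\chi_j$, and \eqref{eq:chij} holds since $T_j\le\ell_j^{3/8}$. Let $\widetilde\cC^{(j)}$ and $\widetilde\psi^{(j)}$ be the remaining sums over $m>j$. We absorb $\chi_j$ in the Gaussian measure by setting
\begin{equation}\label{eq:update}
\cC^{(j+1)}=(1+\widetilde\cC^{(j)}\chi_j)^{-1}\widetilde\cC^{(j)},\qquad\psi^{(j+1)}=(1+\widetilde\cC^{(j)}\chi_j)^{-1}\widetilde\psi^{(j)}.
\end{equation}
With $F=\Xi(K_{j+1},\cdot)$, completing the square gives
\begin{multline*}
\E_{\widetilde\cC^{(j)}}\Big[\big(e^{-\frac12\pscal{\cdot,\chi_j\cdot}}F\big)(\phi+\widetilde\psi^{(j)})\Big]\\
=\det(1+\widetilde\cC^{(j)}\chi_j)^{-1/2}\,e^{-\frac12\pscal{\widetilde\psi^{(j)},\chi_j\psi^{(j+1)}}}\,\E_{\cC^{(j+1)}}F(\phi+\psi^{(j+1)}).
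\end{multline*}
This holds for real sources, and for complex ones by analytic continuation. The operator $\widetilde\cC^{(j)}\chi_j$ is trace-class with norm $O(g)$. The integrals converge because, by \eqref{eq:sigma}, $\log\cG_{j+1}$ is bounded by a quadratic form of norm $O(g)$ relative to either covariance.

We must decompose \eqref{eq:update} again into pieces of finite range. Expand the inverses in Neumann series. Assign each product
$$\pm\,\cC^{(j)}_{m_1}\chi_j\cC^{(j)}_{m_2}\cdots\chi_j\cC^{(j)}_{m_n},\qquad n\ge2,$$
to the index $m=\bar m+n+1$, where $\bar m=\max_im_i$. Do the same when the last factor is $\psi^{(j)}_{m_n}$. The terms with $n=1$ keep their index. This rule is invariant under reversal of the product, so it preserves symmetry. Each index receives finitely many products, of range at most $2n(\ell_{\bar m+1},T_{\bar m+1})\le(\ell_m,T_m)$.

By \eqref{eq:sigma} and \eqref{eq:chij}, the products with given $n$ and $\bar m$ have total size at most $Cng\,\sigma_{\bar m}(Cg\ell_j^{-1/2})^{n-1}$. Since $\sigma_{\bar m}\le b^{20(n+1)}\sigma_m$, we obtain for small $g$
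$$|\widehat\cC_m^{(j+1)}-\widehat\cC_m^{(j)}|\le Cg^2\ell_j^{-1/2}\sigma_m,\qquad|\widehat\psi_m^{(j+1)}-\widehat\psi_m^{(j)}|\le Cgq\,\ell_j^{-1/2}\sigma_m.$$
These bounds are summable in $j$. This proves \eqref{eq:ind}, and with it the positivity of the pieces.

At stage $j_*$ there is a single block, and $|\widehat\cC^{(j_*)}|\le Cg\sigma_{j_*}$ for $k\ne0$. By Lemma~\ref{lem:reg}, the last expectation is $e^{r_{j_*}}$ with $|r_{j_*}|\le C\delta\ell_{j_*}^{-3/8}$. Hence
\begin{equation}\label{eq:Z}
\mathcal Z(\psi)=\mathcal Z^\circ\exp\Big(\sum_{j\le j_*}r_j(\psi)-\frac12\sum_{j<j_*}\pscal{\widetilde\psi^{(j)},\chi_j\psi^{(j+1)}}\Big),\qquad|r_j|\le C\delta T\ell_j^{-3/8},
\end{equation}
where $\mathcal Z^\circ\ne0$ does not depend on the source.

\emph{Step 2: the terms $r_j$.} The source evolves linearly, so for small $c_2$ the above applies to $\psi+z\psi'$ with $|z|\le2c_2\ell_{J'}^{3/4}/q'$. The functions $r_j(\psi+z\psi')$ are holomorphic in this disc. They are constant for $j<J'$, since indices never decrease. The Schwarz lemma yields
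$$\sum_j|r_j(\psi+\psi')-r_j(\psi)|\le C\delta T\ell_{J'}^{-3/8}\cdot q'\ell_{J'}^{-3/4}.$$

\emph{Step 3: the quadratic terms.} Fix $k\ne0$. Put $\bar v=4\pi g|k|^{-2}$ and $S_j=(1+\bar v\sum_{i<j}\widehat{\chi_i})^{-1}$. Then $S_j\bar v$ and $S_j\widehat\psi$ obey the recursion \eqref{eq:update} without removal of the terms of index $j$. Moreover the sum
$$\sum_jS_j\widehat{\chi_j}S_{j+1}=\bar v^{-1}\sum_j(S_j-S_{j+1})=\widehat\chi(1+\bar v\widehat\chi)^{-1}$$
telescopes. We compare the two recursions. The covariances differ initially by $g\widehat w$. Each step adds at most $Cg\sigma_j$ to their difference, and multiplies it by at most $1+C\ell_j^{-1/2}$. By \eqref{eq:sigma}, this difference is at most $Cg\omega_j|k|^{-2}$ throughout step $j$.

The sources agree initially. Step $j$ adds at most $2q\sigma_j1_{j\ge J}+C\ell_j^{-1/2}\omega_j|\widehat\psi|$ to their difference, with the same multiplicative factor. Thus the Fourier transforms of $\widetilde\psi^{(j)}$ and $\psi^{(j+1)}$ differ from $S_j\widehat\psi$ and $S_{j+1}\widehat\psi$ by at most
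$$Cq\,\omega_j|k|^{-2}(1+\ell_J|k|)^{-18}.$$
All four vectors satisfy the same bound without $\omega_j$. As $\sum_j\ell_j^{-1/2}\omega_j\le C|k|^{1/2}$, the bilinear form in \eqref{eq:Z}, evaluated at $(\psi,\psi')$, differs from $\mathcal B(\psi,\psi')$ by at most
$$C\delta Tqq'\,\frac1{L^3}\sum_{k\ne0}|k|^{-3/2}(1+\ell_{J'}|k|)^{-18}\le C\delta Tqq'\ell_{J'}^{-3/2}.$$
The same estimate for $(\psi',\psi')$ completes the proof.
\end{proof}

\subsection{Expanding the propagator of the crystal}\label{sec:crystal}

Constants may now depend on the molecule. We cut the imaginary time interval $[0,\beta]$ into $T$ intervals of length $t$, and take
$$\gk=L^2(0,t),\qquad\gh=L^2(0,t)\oplus\R,\qquad\iota f=\Big(\tau\mapsto\int_0^\tau f,\ \int_0^tf\Big).$$
The norm of $\gh$ is multiplied by a constant so that $\iota$ has Hilbert-Schmidt norm one. Thus $\gk^T=L^2(0,\beta)$. For real $V\in C^4(\T_L)$ and real continuous $f$, let $\cU_\beta(V,f)$ be the propagator from $0$ to $\beta$ of
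$$\partial_\tau\Psi=-\big(H_L+f(\tau)\rho(V)\big)\Psi.$$

\begin{proposition}[Polymer representation]\label{prop:polymer}
There are $t,h,a_0>0$ with the following property. Let $a\ge a_0$ and $g=1/(ah^2)$. For each $L$ there are a number $E^0$ and a nonempty open ball $\mathcal O$ of the $N$-electron space such that, for all $T$ and all $\Psi,\Psi'\in\mathcal O$,
\begin{equation}\label{eq:rep}
\pscal{\Psi',\cU_\beta(V,f)\Psi}=e^{-\beta E^0}\mathcal Z(\psi),\qquad\psi=ih^{-1}V\otimes f,
\end{equation}
provided that $\|\psi\|_0<1$. The pair $(K,K^\circ)$ defining $\mathcal Z$ is admissible, has norms at most $\min(\delta_*,C\delta_a)$, and is independent of $V$ and $f$. The activity $K^\circ(X)$ is independent of $\Psi,\Psi',T$ and is invariant under integer translations in space and time. It is independent of $L$ when $X$ has spatial diameter less than $L/2$.
\end{proposition}

\begin{proof}
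\emph{Step 1: the Gaussian field.} Let $H^w$ be the operator \eqref{eq:HL} with $G_L$ replaced by the periodization of $w$, plus a constant fixed in Step 2. Let $v_L$ be the periodization of $v$ without its zero mode. As $N$ is fixed,
$$H_L=H^w+\frac1{2a}\iint v_L(x-x')\,d\rho(x)\,d\rho(x')+E^0$$
for some constant $E^0$. The middle term is a bounded operator.

Let $p=-i\nabla/a$. For a function $W$ on $\T_L$, let $H^w[W]=e^{-i\rho(W)}H^we^{i\rho(W)}$. It is obtained from $H^w$ by replacing $p$ with $p-a^{-1}\nabla W$. Now let $W=(W(\tau),W^{\rm e})$ be a field at a single time $n$, with $W(\tau)$ a step function of $\tau\in(0,t)$. We define $\cT(W)$ as the propagator of $-H^w[W(\tau)]$ over $(0,t)$, followed by $e^{i\rho(W^{\rm e})}$.

Suppose that $W(\tau)$ takes the values $0=W_0,\dots,W_{m-1}$ on $m$ equal intervals, and that $W^{\rm e}=W_m$. Then $\cT(W)$ is the ordered product of the operators
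$$e^{i\rho(W_l-W_{l-1})}e^{-tH^w/m}.$$
Take for $W_l$ the value at $\tau=lt/m$ of a Brownian motion with covariance $\min(\tau,\tau')\,a^{-1}v_L(x-x')$, plus $iV\int_0^\tau f$. The expectation of the product is the Trotter approximation of $e^{tE^0}\cU_t(V,f)$. The products are uniformly bounded, and the step functions converge in probability in $C^4(\T_L,\gh)$. We shall see in Step 3 that $\cT$ extends continuously to all fields with $\|{\rm Im}\,W\|_0<h$. Therefore
\begin{equation}\label{eq:SG}
e^{\beta E^0}\cU_\beta(V,f)=\E_{gv}\Big[\cT\big(h(\phi+\psi)_T\big)\cdots\cT\big(h(\phi+\psi)_1\big)\Big].
\end{equation}

\emph{Step 2: one Fock space per cell.} Let $U_c=c+(-3/5,3/5)^3$. Choose real functions $\theta_c\in C_c^\infty(U_c)$, translates of one another, with $\sum_c\theta_c^2=1$ and $\theta_c=1$ on $c+[-2/5,2/5]^3$. Multiplication by the column vector $\theta=(\theta_c)$ embeds $L^2(\T_L)$ isometrically in $\bigoplus_cL^2(U_c)$. The Fock space over this sum, with spin, is the graded tensor product of the Fock spaces of the cells. We denote their number operators by $\cN_c$. The Hermitian matrix
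$$\Theta=-\frac ia\big(\theta\,\nabla\theta^T-\nabla\theta\,\theta^T\big)$$
is $O(1/a)$ and vanishes on the cubes $c+[-2/5,2/5]^3$. A direct computation shows that $p+\Theta$ commutes with the projection $\theta\theta^T$ and that $(p+\Theta)\theta=\theta p$. Hence $H^w[W]$ is the restriction, to a reducing subspace, of the operator with kinetic energy $\frac12(p+\Theta-a^{-1}\nabla W)^2$ and the same potentials on all the copies. Its one-particle form domain is $\bigoplus_cH_0^1(U_c)$.

Let $\Omega_c$ be the state $\Phi$, rescaled and centred at $c$, smoothly cut off to $|x_i-c|<1/10$ and normalized. Put $\Omega=\bigotimes_c\Omega_c$, which lies in the physical subspace, and $P_c=|\Omega_c\rangle\langle\Omega_c|$. In the cell $c$, with kinetic energy $\mathcal K_c=\sum_ip_i^2/2$, let
$$H_c=\mathcal K_c-\frac1a\sum_iw\star\rho_c^{\rm nuc}(x_i)+\frac1a\sum_{i<j}w(x_i-x_j)-\mu\cN_c-e_a.$$
The number $e_a$ is chosen so that $\pscal{\Omega_c,H_c\Omega_c}=0$, and the constant in $H^w$ is $-\mu N-e_aL^3$. Since $v$ is bounded and $\Phi$ decays exponentially, $e_a=E_Z-\mu Z+O(1/a)$ and $\|H_c\Omega_c\|\le C/a$. Thus $Q_c:=H_c-P_c^\perp H_cP_c^\perp$ has norm at most $C/a$. For large $a$ and some $c_0>0$,
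\begin{equation}\label{eq:cell}
H_c\ge\tfrac12\mathcal K_c+2c_0\cN_c-C,\qquad H_c-Q_c\ge c_0(1+\cN_c)P_c^\perp.
\end{equation}
For the first bound, drop the repulsion and use the Pauli principle: the operator $-\Delta/4-\sum_lz_l|x-R_l|^{-1}$ has finitely many eigenvalues below $\mu/2$. This also gives the second bound for large particle numbers. For the finitely many other values $n$ of $\cN_c$, it follows from (A), since $H_c\ge H_n^{\rm mol}-E_Z-\mu(n-Z)-C/a$ after rescaling.

Let $w_{cc'}\ge0$ be the interaction between the electrons of the copies $c\ne c'$. It vanishes unless $c$ and $c'$ touch. By the choice of the supports, $w_{cc'}P_c=P_cw_{cc'}=0$, and the electrons of the copy $c$ do not feel the nuclei of the other cells.

For $z\in\C^\Lambda$, we replace $p$ by $p_c=p-z_ca^{-1}\nabla W(\tau)$ in the copy $c$, and set
$$H(z,\tau)=\sum_c\Big(H_c[z_cW(\tau)]+(z_c-1)Q_c+z_c\mathcal J_c\Big)+\sum_{\{c,c'\}}w_{cc'}.$$
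Here $\mathcal J_c$ is the second quantization of the terms containing $\Theta$ in the kinetic energy density of ${\rm diag}(p_{c'})+\Theta$, integrated over the unit cube centred at $c$. It only involves the cells touching $c$. All forms are continued holomorphically from real values of $z_cW$. With $\rho_c$ the charge of the cell $c$, let
$$\mathcal R(z)=\prod_c\exp\Big(iW^{\rm e}(c)(Z-\cN_c)+iz_c\,\rho_c\big(W^{\rm e}-W^{\rm e}(c)\big)\Big).$$
Let $\cT(z,W)$ be the propagator of $-H(z,\tau)$ over $(0,t)$, followed by $\mathcal R(z)$. At fixed total particle number it is a finite product of semigroups of sectorial forms and a bounded factor, so it is holomorphic in $(z,W)$. For $z\equiv1$ it restricts to $\cT(W)$.

\emph{Step 3: expansion at one time.} Let $z$ be supported in $I\subset\Lambda$, and let $I^+$ be the set of cells touching $I$. For $c\notin I^+$, $P_c$ commutes with $H(z,\tau)$ and $\mathcal R(z)$. For $S\subset\Lambda\setminus I^+$ and $Y=I^+\cup S$, put
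$$\Pi_{I,S}=\prod_{c\in S}P_c^\perp\prod_{c\notin Y}P_c.$$
The number $\cN_Y=\sum_{c\in Y}\cN_c$ is conserved on the range of this projection. Suppose that $|{\rm Im}\,W^{\rm e}|\le1$ and that, for all $c$,
\begin{equation}\label{eq:calm}
\sup_{U_c}\big|{\rm Im}\,z_c\big(W^{\rm e}-W^{\rm e}(c)\big)\big|\le1,\qquad\lambda_c(\tau):=\int_0^\tau\sup_{U_c}|\nabla\,{\rm Im}(z_cW)|^2\le1
\end{equation}
for $\tau\le t$. We claim that if $|z_c|\le s$, if $t$ is large, and if $a$ is large depending on $s$, then
\begin{equation}\label{eq:Tz}
\|\cT(z,W)\Pi_{I,S}\|\le\exp\big(C_2t|I|-c_0t|S|/2\big),
\end{equation}
with $C_2$ independent of $t$ and $s$.

To see this, multiply the solution by $\exp(-\sum_c\lambda_c(\tau)\cN_c)$. This adds $\sum_c\dot\lambda_c\cN_c$ to $H(z,\tau)$, and multiplies the matrix entries of the $\mathcal J_c$ by factors at most $e$. In $H_c[z_cW]$, the real part of $z_cW$ is a pure gauge. Its imaginary part lowers the real part of the form by at most $\dot\lambda_c\cN_c/(2a^2)$. By the Cauchy-Schwarz inequality, $z_c\mathcal J_c$ is bounded by $Cs/a$ times the sum, over the cells $c'$ touching $c$, of $(1+\dot\lambda_{c'})\cN_{c'}$ and of the kinetic energy in the gauge ${\rm Re}(z_{c'}W)$. We use the first inequality of \eqref{eq:cell} on $I^+$, the second one on $S$, and $w_{cc'}\ge0$. The real part of the new generator is then at least $c_0(\cN_Y+|S|)-C|I|$. Removing the weight and applying $\mathcal R(z)$ costs at most $\exp(C\cN_Y+C|Y|)$. This proves \eqref{eq:Tz}.

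Let $\gamma>0$ be small. We fix $t$ with $e^{-c_0t/2}\le\gamma$, and then $s$ with $2e^{C_2t}/s\le\gamma^{27}$. Let $W=h(\phi+\xi)$, with $\phi$ real and $\|\xi\|_0<1$, and write $|\phi|_c$ for the seminorm $|\phi|_{0,B}$ of the block at $c$. We allow $|z_c|\le s$ when $|\phi|_c\le s$, and only $z_c\in\{0,1\}$ otherwise. By the Sobolev inequality on $U_c$, the conditions for \eqref{eq:Tz} hold for all such $z$ if $h$ is small, depending on $s$ and $t$. This fixes $h$.

By inclusion-exclusion, $\cT(1,W)=\sum_{Y\subset\Lambda}\cT_Y(W)$, where
$$\cT_Y(W)=\sum_{I,S:\ I^+\cup S=Y}\ \sum_{I'\subset I}(-1)^{|I\setminus I'|}\,\cT(1_{I'},W)\,\Pi_{I,S}.$$
The inner sum is a difference in each variable $z_c$, $c\in I$. By the Schwarz lemma, each difference yields a factor $2/s$ if $|\phi|_c\le s$. Otherwise it yields a factor $2\le(2/s)|\phi|_c$. As $|Y|\le27|I|+|S|$, we obtain
\begin{equation}\label{eq:TY}
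\|\cT_Y(W)\|\le(2\gamma)^{|Y|}\prod_{c\in Y}(1+|\phi|_c).
\end{equation}
This bound does not depend on the steps of $W$. By Cauchy's inequality, $\cT_Y$ is locally Lipschitz on step fields, and it extends holomorphically by density.

By construction, $\cT_Y$ is the product of the $P_c$, $c\notin Y$, and of one number-conserving operator for each component of $Y$. That operator acts in the cells $c$ of the component and depends only on $W$ in the corresponding sets $U_c$. In particular $\cT_\emptyset=|\Omega\rangle\langle\Omega|$.

\emph{Step 4: polymers.} For a union $X$ of $0$-blocks with time sections $X_n$, set
$$K^\circ(X,\phi)=\big\langle\Omega,\cT_{X_T}(h\phi_T)\cdots\cT_{X_1}(h\phi_1)\Omega\big\rangle.$$
This number factorizes over the components of $X$. Indeed, we may replace the Fock space of $c$ by a new copy after each occurrence of $P_c$. Different components then act by even operators on disjoint sets of copies, in a product of even states.

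The total charge is zero, so adding a constant to $\phi_n$ does not change $K^\circ(X)$. Complex conjugation gives $\overline{K^\circ(X,\phi)}=K^\circ(X,-\overline\phi)$. By \eqref{eq:Sob},
\begin{equation}\label{eq:poly}
\prod_{B\subset X}(1+|\phi|_{0,B})^5\le C^{|X|}\cG_0(X,\phi)
\end{equation}
with a numerical constant. Hence \eqref{eq:TY} gives $\|K^\circ\|_0\le\delta_*/2$ if $\gamma$ is small.

Write $\Psi=\Omega+\Psi_1$ and $\Psi'=\Omega+\Psi_1'$, and expand the matrix element of \eqref{eq:SG}. In the terms containing $\Psi_1$, add the whole first time section to $X$. In those containing $\Psi_1'$, add the whole last one. The terms factorize over the components of the enlarged set, and collecting them defines $K$. It differs from $K^\circ$ only on polymers containing a whole time section, and these meet the axis. By \eqref{eq:TY}, $\|K-K^\circ\|_0\le C_L(\|\Psi_1\|+\|\Psi_1'\|)$ for small $\Psi_1,\Psi'_1$, with $C_L$ independent of $T$. We take for $\mathcal O$ a ball around $\Omega$ so small that this is at most $\min(\delta_*/2,a^{-2})$.

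\emph{Step 5: non-polar molecules.} It remains to show that $\|K^\circ\|_0\le Ca^{-2}$ in this case. Let $z$ be allowed and supported in $I\ne\emptyset$, and let $\varrho=1+\max_{c\in I}|\phi|_c$. Constants $C'$ may depend on $s$ and $t$. We have $\mathcal J_c\Omega=w_{cc'}\Omega=0$. The vector potential and $Q_c$ carry a factor $1/a$, and the electrons of $\Omega_c$ are at distance $O(1/a)$ from $c$ in quadratic mean. Hence
$$\int_0^t\|H(z,\tau)\Omega\|\,d\tau+\|(\mathcal R(z)-1)\Omega\|\le C'e^{C|I|}\varrho^2a^{-1},$$
and the same holds for the adjoints. The expectations in $\Omega$ of the terms of order $1/a$ vanish: $\Omega_c$ is real and so carries no current, $\pscal{\Omega_c,Q_c\Omega_c}=0$, and the dipole of $\Omega_c$ is exponentially small. Therefore
$$\int_0^t|\pscal{\Omega,H(z,\tau)\Omega}|\,d\tau+|\pscal{\Omega,(\mathcal R(z)-1)\Omega}|\le C'e^{C|I|}\varrho^2a^{-2}.$$
The proof of \eqref{eq:Tz} also bounds the propagators between intermediate times. If $C_2$ was chosen large enough, Duhamel's formula, applied once and then twice, gives
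\begin{gather*}
\|(\cT(z,W)-1)\Omega\|+\|(\cT(z,W)^*-1)\Omega\|\le C'e^{C_2t|I|}\varrho^2a^{-1},\\
|\pscal{\Omega,(\cT(z,W)-1)\Omega}|\le C'e^{C_2t|I|}\varrho^4a^{-2}.
\end{gather*}
The constant $1$ disappears when we take differences in $z$. At the first time of a polymer, $\cT_Y$ acts on $\Omega$, so that only $S=\emptyset$ contributes. The same is true of $\cT_Y^*$ at the last time. We thus gain a factor $C'\varrho^2/a$ over \eqref{eq:TY} at both ends, or $C'\varrho^4/a^2$ if they coincide. We conclude by \eqref{eq:poly}.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:energy}}

We increase $a_0$ so that $g\le g_*$, and put $\delta=\min(\delta_*,C\delta_a)$. The form $\chi$ is an operator in time, and the blocks have broken the invariance under time translations. To recover this invariance we first allow the external charge to depend on time.

Let $\mathfrak K$ be the completion, for the mean square over $\R$, of the space of real locally square integrable functions having a period of the form $2^nt$. Trigonometric polynomials are dense in $\mathfrak K$. Its only vectors invariant under all translations are the constants. For a trigonometric polynomial $f\in\mathfrak K$ with $|f|\le1$, define
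$$E_L(\nu,f)=-\lim_{\beta\to\infty}\frac1\beta\log\big\|\cU_\beta(a^{-1}G_L\star\nu,f)\big\|+\frac{\|f\|_{\mathfrak K}^2}{2a}D_L(\nu,\nu).$$
The limit is determined by the spectral radius of the propagator over one period. We have $E_L(\nu,1)=E_L(\nu)$. Moreover $E_L(\nu,f)$ is unchanged when $f$ is translated, because the spectral radius of a product of two operators does not depend on their order.

\emph{Step 1: the sources.} For $\nu$ of radius $R$, let $J$ be the first index with $\ell_J\ge2R$. Up to a constant, $G_L\star\nu$ is the periodization of $\sum_{m\ge J}V_m$, where
$$V_J=\Big(w+\sum_{m<J}v_m\Big)\star\nu,\qquad V_m=v_{m-1}\star\nu\quad(m>J).$$
Each $V_m$ is supported in $\{|x|\le\ell_m\}$ and satisfies $|\widehat{V_m}|\le C[\nu]_R\,\sigma_m$. The corresponding source in \eqref{eq:rep} is therefore of type $(J,Cq/a)$. We treat $\nu'$ in the same way. For small $c_*$, Propositions~\ref{prop:RG} and~\ref{prop:polymer} both apply.

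The resulting estimate is uniform in $\Psi,\Psi'\in\mathcal O$, and $\mathcal B$ does not depend on these vectors. The supremum of $|\pscal{\Psi',\cU_\beta\Psi}|$ over $\mathcal O\times\mathcal O$ is comparable to $\|\cU_\beta\|$, with constants independent of $\beta$. The estimate thus holds for the ratio of the norms, up to a term which stays bounded as $\beta\to\infty$.

\emph{Step 2: the limits of $\chi$.} Each entry of $\chi_j$ is computed, in finitely many steps, from the values of $K^\circ$ on the polymers of a bounded region. Indeed the maps of Lemma~\ref{lem:step} are local, and each $\cC_m^{(j)}$ is a finite sum of products of finite range. Consequently $\chi_j$ coincides with a $T_j$-periodic band matrix $\chi_{j,L}$, except in layers at the two ends of the time interval whose thickness is independent of $T$. At fixed $L$, only finitely many $\chi_j$ are nonzero.

For the same reason, $\chi_{j,L}$ equals a matrix $\chi_{j,\infty}$ independent of $L$ as soon as $L\ge10^3\ell_{j+1}$. All these matrices act on $\mathfrak K$ and satisfy \eqref{eq:chij}. We set
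$$\mathcal A(k)=|k|^2+4\pi g\sum_{j\ge0}\widehat{\chi_{j,\infty}}(k).$$
This is a quadratic form in $k$ with values in the symmetric operators on $\mathfrak K$, and $\|\mathcal A(k)-|k|^2\|\le Cg\delta|k|^2$. Replacing $\chi_{j,\infty}$ by $\chi_{j,L}$ changes it by at most $Cg\delta L^{-1/2}|k|^2$.

We divide the estimate of Step 1 by $\beta$ and let $j_*\to\infty$, term by term in the Neumann series for $\mathcal B$. We then add the bare Coulomb energies, using $g=1/(ah^2)$ and $1-\bar v\widehat\chi(1+\bar v\widehat\chi)^{-1}=(1+\bar v\widehat\chi)^{-1}$. The result is that
\begin{equation}\label{eq:withf}
a\big(E_L(\nu+\nu',f)-E_L(\nu,f)\big)-\frac{4\pi}{L^3}\sum_{k\ne0}\overline{\big(\widehat\nu+\tfrac12\widehat{\nu'}\big)}\,\widehat{\nu'}\,\pscal{f,\mathcal A(k)^{-1}f}_{\mathfrak K}
\end{equation}
is bounded in modulus by the right side of \eqref{eq:main}. Here the replacement of $\chi_{j,L}$ by $\chi_{j,\infty}$ costs $C\delta a^{-1}(q+q')q'L^{-1/2}/R'$, which is acceptable as $R'\le L$.

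\emph{Step 3: the matrix $\eM$.} Apply \eqref{eq:withf} to the pair $(0,\nu_\eta)$, with $\nu\in C_c^\infty(\R^3,\R)$. Divide by $\eta$, and let $L\to\infty$ and then $\eta\to0$. We find that
$$\int_{\R^3}|\widehat\nu(k)|^2\pscal{f,\mathcal A(k)^{-1}f}_{\mathfrak K}\,dk$$
is unchanged when $f$ is translated. By density, we may let $|\widehat\nu|^2$ concentrate at two opposite points. Hence $\mathcal A(k)$ commutes with all time translations, for each $k\ne0$. The function $\mathcal A(k)1$ is then constant, so $1$ is an eigenvector of $\mathcal A(k)$. We define the symmetric matrix $\eM$ by
$$\boxed{k^T\eM k=\pscal{1,\mathcal A(k)1}_{\mathfrak K}.}$$
Then $\pscal{1,\mathcal A(k)^{-1}1}_{\mathfrak K}=(k^T\eM k)^{-1}$, and \eqref{eq:withf} with $f=1$ gives \eqref{eq:main}. We also have
\begin{equation}\label{eq:epsbound}
|\eM-1|\le C\delta_a/a.
\end{equation}

Finally, $E_L(\nu)-D_L(\nu,\nu)/(2a)$ is concave in $\nu$, being an infimum of affine functions. Thus $a(E_L(\nu_\eta)+E_L(-\nu_\eta)-2E_L(0))\le D_L(\nu_\eta,\nu_\eta)$. In the same limit as above, this gives $(k^T\eM k)^{-1}\le|k|^{-2}$, that is, $\eM\ge1$. \qed

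\subsection{Proof of Theorem~\ref{thm:macro}}

Let $\xi$ be an external charge of radius $R'$, with $R\le R'\le L$. Using a ground state of $H_L(\nu)$ as a trial state, we get for real $s$
$$a\big(E_L(\nu+s\xi)-E_L(\nu)\big)\le s\int_{\R^3}V_{\nu,L}\,\xi+\frac{s^2}2D_L(\xi,\xi).$$
We insert \eqref{eq:main}, divide by $s$ and let $s\to0^\pm$. This yields
\begin{equation}\label{eq:pot}
\Big|\int_{\R^3}V_{\nu,L}\,\xi-D_L^{\eM}(\nu,\xi)\Big|\le C[\xi]_{R'}\Big(R'^{-9/8}+a^{-1}[\nu]_RR'^{-3/2}\Big).
\end{equation}
Now fix $\xi\in C_c^\infty(\R^3,\R)$. For any potential $V$,
$$\int\eta^{-1}V(\eta^{-1}x)\,\xi(x)\,dx=\eta^{-1}\int V\xi_\eta.$$
We apply \eqref{eq:pot} to $(\nu_\eta,\xi_\eta)$ in case (1), and to $(\nu,\xi_\eta)$ in case (2), with $R'$ a fixed multiple of $\eta^{-1}$. The hypotheses hold for small $\eta$ and large $\eta L$, and the error is $O(\eta^{1/8})$. The main term is
$$\frac{4\pi}{(\eta L)^3}\sum_{k\in\frac{2\pi}{\eta L}\Z^3\setminus\{0\}}\frac{\overline{\widehat\nu(k)}\,\widehat\xi(k)}{k^T\eM k}$$
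in case (1), and the same sum with $\widehat\nu(\eta k)$ in case (2). These Riemann sums converge to the corresponding integrals. It remains to recall that $4\pi/(k^T\eM k)$ is the Fourier transform of $(\det(\eM)\,x^T\eM^{-1}x)^{-1/2}$. \qed

\subsection{Proof of Theorem~\ref{thm:dilute}}

The factor $\delta_a=a^{-2}$ in \eqref{eq:main} allows us to let $a\to\infty$ in a fixed supercell. Let $k_0\in2\pi\Z^3\setminus\{0\}$, and choose a smooth $\nu$ of radius $1$ whose $\Z^3$-periodization is $(4\pi)^{-1}|k_0|^2\cos(k_0\cdot x)$. Then
$$V:=G_L\star\nu_{1/L}=L^{-1}\cos(k_0\cdot x/L).$$
Let $e(V)$ be the lowest eigenvalue of $\widetilde H=H_L+\rho(V)-\pscal{\Omega,H_L\Omega}$. For large $L$, Theorem~\ref{thm:energy} applies to the pairs $(0,\pm a\nu_{1/L})$ for all $a\ge a_0$. It gives, uniformly in $a$,
\begin{equation}\label{eq:second}
a^2\big(e(V)+e(-V)-2e(0)\big)=-\frac{a^3\,k_0^T(\eM-1)k_0}{8\pi L}\;\frac{|k_0|^2}{k_0^T\eM k_0}+O(L^{-9/8}).
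\end{equation}

We compute the limit of the left side at fixed large $L$. As $\|\rho_c(V)\Omega_c\|\le C/a$, we have
$$\pm\rho_c(V)\le CL^{-1}(1+\cN_c)P_c^\perp+C/a.$$
The $Q_c$ and the interaction through $v_L$ are $O(1/a)$ in norm. The $\mathcal J_c$ are $O(1/a)$ relative to $1+\sum_c(H_c-Q_c)$. By \eqref{eq:cell}, the compression $\widetilde H^\perp$ of $\widetilde H$ to $\Omega^\perp$ is therefore at least $c_0/2$ for large $a$. With $u$ the projection of $\widetilde H\Omega$ on $\Omega^\perp$, the Schur complement formula reads
$$e(V)=\pscal{\Omega,\rho(V)\Omega}-\big\langle u,(\widetilde H^\perp-e(V))^{-1}u\big\rangle.$$
The first term is odd in $V$, so it drops out of \eqref{eq:second}.

On the support of $\Omega$, the operator $H_L$ is the sum of the molecular Hamiltonians and of $a^{-1}$ times a smooth function of the positions. The electrons are at distance $O(1/a)$ from the lattice sites. Hence $e(V)\to0$ and
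$$au-\sum_c\nabla V(c)\cdot d_c\,\Omega\longrightarrow0,$$
where $d_c$ is the dipole operator of the cell $c$ in atomic units. Let $y$ be the sum over $c$ of the vectors obtained from $\Omega$ by replacing $\Omega_c$ with $(H_Z^{\rm mol}-E_Z)^{-1}(\nabla V(c)\cdot d)\Phi$, rescaled and cut off in the same way, and projected on $\Omega^\perp$. Every cell is neutral in $y$, so $\rho(V)y\to0$. It follows that $(\widetilde H^\perp-e(V))y-au\to0$. The left side of \eqref{eq:second} thus converges to
$$-\sum_{c\in\Lambda}\nabla V(c)^T\alpha\,\nabla V(c)=-\frac{k_0^T\alpha k_0}{2L}.$$
Together with \eqref{eq:epsbound}, this shows that
$$\limsup_{a\to\infty}\big|a^3k_0^T(\eM-1)k_0-4\pi k_0^T\alpha k_0\big|\le C_{k_0}L^{-1/8}.$$
We let $L\to\infty$. Since $k_0$ is arbitrary, the theorem follows. \qed

\subsection{Proof of Proposition~\ref{prop:He}}

We have $E_0=0$ and $E_1=-2$. The trial function $e^{-27(|x_1|+|x_2|)/16}$ gives $E_2\le-(27/16)^2<-2.847$. Without spin and statistics, the two-electron ground state is unique and positive \cite{RS}, hence symmetric. Thus $E_2$ is simple, with a singlet eigenfunction.

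For $n\ge3$ we use Bazley's method of lower bounds \cite{Baz}. Let $P$ be the rank-two projection on the $1s$ orbitals of ${\rm He}^+$, so that $-\Delta/2-2/|x|\ge-\frac12-\frac32P$. For two independent $1s$ electrons, the mean of $|x_1-x_2|^2$ is $3/2$, so the mean of $|x_1-x_2|$ is at most $\sqrt{3/2}$. The Cauchy-Schwarz inequality then gives $|x_1-x_2|^{-1}\ge\sqrt{2/3}\;P\otimes P$. The number $m$ of electrons in the range of $P$ is $0$, $1$ or $2$. Therefore
$$E_n\ge-\frac n2+\min_{m=0,1,2}\Big(-\frac{3m}2+\sqrt{\frac23}\,\frac{m(m-1)}2\Big)>-\frac n2-2.184.$$
Take $\mu=-0.845$. Then $E_2-2\mu<-1.157$, while $E_0=0$, $E_1-\mu=-1.155$ and $E_n-\mu n>0.345\,n-2.184\ge-1.149$ for $n\ge3$. This is (A). \qed

\end{document}
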